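\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.3in]{geometry}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\x}{\mathbf x}
\newcommand{\h}{\mathbf h}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dint}{\,\mathrm d}
\DeclareMathOperator{\meas}{meas}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Uniform bounds in Birch's theorem for forms in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

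\begin{document}

\begin{abstract}
We prove Birch's asymptotic formula with an error term that does not depend on the coefficients of the forms. In particular, a nonsingular form of degree \(d\) in \(n>d2^d\) variables has \(O_{d,n}(B^{n-d})\) integer zeros of height at most \(B\).
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let \(F=(F_1,\ldots,F_R)\) be a system of integral forms of degree \(d\geq2\) in \(\x=(x_1,\ldots,x_n)\). Put
\[
 \sigma=\sigma(F)=\max_{b\in\CC^R\setminus\{0\}}\dim\{\x\in\CC^n:\nabla(b\cdot F)(\x)=0\}.
\]
For one form this is the dimension of the affine singular locus. For a smooth complete intersection it is at most \(R-1\). Given \(m\in\ZZ^R\), let \(N_F(B;m)\) be the number of \(\x\in\ZZ^n\cap[-B,B]^n\) with \(F(\x)=m\). When \(n\) is large enough, Birch \cite{birch} showed that
\begin{equation}\label{eq:asymptotic}
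 N_F(B;m)=\mathfrak S(m)\,\mathfrak J(B^{-d}m)\,B^{n-Rd}+O(B^{n-Rd-\delta}),
\end{equation}
where \(\mathfrak S\) is the singular series and \(\mathfrak J\) is the singular integral. His implied constant depends on \(F\).

For \(R=1\), Birch requires \(n-\sigma>(d-1)2^d\). This was relaxed by Browning and Prendiville \cite{bp} and by Diao and Wurzinger \cite{dw1}, who have since reached \(n-\sigma\geq2^{d+1}-3\) for a smoothly weighted count \cite{dw2}. For systems, Rydin Myerson obtained \eqref{eq:asymptotic} when \(n\geq(d2^d+1)R\). His results cover smooth complete intersections if \(d\leq3\) \cite{rm1,rm2}, and generic ones in higher degree \cite{rm3}. All of these theorems concern a fixed \(F\).

The dependence on \(F\) has been studied from two directions. Van Ittersum \cite{vi} made Birch's error term explicit, and it grows like a power of the coefficients. His formula therefore says nothing when the coefficients are large compared with \(B\). On the other side, the determinant method of Heath-Brown \cite{hb02} and Salberger \cite{salberger} gives bounds that are independent of the coefficients, such as \(O(B^{n-2+\eps})\) for irreducible forms of degree \(d\geq4\). By counting modulo products of good primes, Heath-Brown \cite{hb94} and Marmon \cite{marmon} obtained the exponents \(n-3+O(1/n)\) and \(n-4+O(1/n)\) for nonsingular forms of degree at least \(3\) and \(4\). We know of no uniform bound with the expected exponent \(n-d\) for nonsingular forms of any degree \(d\geq3\).

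Here we remove the dependence on \(F\) from \eqref{eq:asymptotic} altogether. Identify a form with its vector of coefficients. The \emph{height} \(A(F)\) is the covolume of the lattice of integral forms in the span of \(F_1,\ldots,F_R\). We call \(F\) \emph{primitive} if it is a basis of this lattice. Passing to a primitive system does not change the zeros. We write
\[
 \kappa=\frac{d2^dR}{n-\sigma}.
\]

\begin{theorem}\label{thm:main}
There is \(\delta=\delta(d,n,R)>0\) with the following property. Let \(F\) be a primitive system such that
\begin{equation}\label{eq:hypothesis}
 n-\sigma>d2^dR.
\end{equation}
Then \eqref{eq:asymptotic} holds for all \(B\geq1\) and \(m\in\ZZ^R\), with an implied constant depending only on \(d\), \(n\) and \(R\).
\end{theorem}

Condition \eqref{eq:hypothesis} holds for smooth complete intersections with \(n\geq(d2^d+1)R\). For a single form it asks for more variables than \cite{birch,dw2}, so we do not lower the number of variables needed for the Hasse principle in that case. In particular, we leave open whether the quadratic bound of Hase-Liu \cite{hl} over function fields has an analogue over \(\QQ\).

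For systems of large height, Theorem~\ref{thm:main} holds because the count and the main term are both small. The bound for the count extends to complex polynomials. For these we put \(A(F)=\infty\) if the span of \(F\) is not defined over \(\QQ\).

\begin{theorem}\label{thm:upper}
Let \(f_1,\ldots,f_R\in\CC[\x]\) have degree \(d\), and suppose that the system \(F\) of their leading forms satisfies \eqref{eq:hypothesis}. Let \(\x_0\in\ZZ^n\) and \(B\geq1\). Then the number of common integer zeros of the \(f_i\) in \(\x_0+[-B,B]^n\) is
\[
 \ll_{d,n,R}B^{n-Rd}\min\{A(F),B\}^{-\delta},
\]
for some \(\delta=\delta(d,n,R)>0\). In particular, it is \(O_{d,n,R}(B^{n-Rd})\).
\end{theorem}

\begin{theorem}\label{thm:constant}
Let \(F\) be a primitive system satisfying \eqref{eq:hypothesis}. Then \(\mathfrak S\) and \(\mathfrak J\) converge absolutely, and for all \(m\in\ZZ^R\) and \(t\in\RR^R\) we have
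\[
 \mathfrak S(m)\,\mathfrak J(t)\ll_{d,n,R}A(F)^{-(1-\kappa)/(dR)}.
\]
\end{theorem}

Put \(c_F=\mathfrak S(0)\mathfrak J(0)\). By Theorem~\ref{thm:constant}, for given \(d,n,R\) only finitely many of these varieties have \(c_F\) above any given positive number. For a single form in more variables, the error term can be made near-optimal in a long range.

\begin{theorem}\label{thm:sharp}
Let \(R=1\) and \(0<\eta\leq\frac12\). Let \(F\) be a primitive form with \(n-\sigma\geq d^32^{d+1}/\eta\). If \(B^{d-\eta}\geq A(F)\), then
\[
 N_F(B;0)=c_FB^{n-d}+O_{d,n,\eta}(B^{n-d-1+\eta}).
\]
\end{theorem}

\begin{corollary}\label{cor:least}
Let \(F\) and \(\eta\) be as in Theorem~\ref{thm:sharp}, and suppose that \(c_F>0\). Then \(F\) has a nonsingular zero \(\x\in\ZZ^n\) with
\[
 \max_i|x_i|\ll_{d,n,\eta}c_F^{-1/(1-\eta)}.
\]
\end{corollary}

The exponents in the last three results tend to the best possible values as \(n-\sigma\to\infty\), for \(R=1\) and, in the corollary, for even \(d\); see Remark~\ref{rem:sharp}. Elsenhans and Jahnel \cite{ej1} asked whether the smallest point on a diagonal cubic surface has height \(O(\tau^{-1-\eps})\), where \(\tau\) is its Tamagawa number. They also proved a finiteness property of \(\tau\) in that family \cite{ej2}. Corollary~\ref{cor:least} and Theorem~\ref{thm:constant} are the corresponding statements for arbitrary forms in many variables.

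\medskip
The usual minor arc argument turns a large exponential sum into a rational approximation, and the denominator it produces grows with \(F\). Our proof uses three steps instead.
First, Proposition~\ref{prop:large-values} shows that two large values cannot differ by a fraction whose denominator is a suitable power of a prime of good reduction. This bounds the measure of the large values at a cost of only \((\log 2A(F))^R\). It is a \(p\)-adic version of the repulsion principle of Rydin Myerson \cite{rm1}, which goes back to Bentkus and G\"otze \cite{bg}. Measure bounds for large values are also the basis of \cite{dw2}, and Chow and Dietmann \cite{cd} count large Weyl sums in cosets of a similar kind.
Second, Proposition~\ref{prop:integral} gains a power of the height, which removes the logarithm. Walsh \cite{walsh} used a saving in the height for a similar purpose in the determinant method.
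Third, a system of very large height is replaced by one of height \(B^{O(1)}\) without increasing \(\sigma\). This adapts a device from \cite{hb02}.

\subsection*{Notation}
Implied constants and the constants \(C,C_1\) may depend on \(d,n,R,\eps\) and \(\eta\), but never on \(F\). The same applies to the phrase ``\(B\) is large''. We write \(\e(z)=\exp(2\pi iz)\) and \(\TT=\RR/\ZZ\). For a real vector or form, \(|\cdot|\) is the maximum norm and \(\|\cdot\|\) is the distance to the nearest integer vector in that norm. Put \(N=\binom{n+d-1}{d}\).

\section{Auxiliary results}\label{sec:auxiliary}

Fix an integer \(\sigma\geq0\) satisfying \eqref{eq:hypothesis}, so that \(0<\kappa<1\). In this section \(F\) is a primitive system with \(\sigma(F)\leq\sigma\), and \(A=A(F)\geq1\). Our results are unaffected by the action of \(\mathrm{GL}_R(\ZZ)\) on \((F,m)\). We may therefore take \(F\) to be a reduced basis, so that
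\begin{equation}\label{eq:reduced}
 |\gamma|\ll|\gamma\cdot F|\ll A|\gamma|,\qquad\text{for }\gamma\in\RR^R.
\end{equation}
For \(\alpha\in\TT^R\), define
\[
 S(\alpha)=\sum_{|\x|\leq B}\e(\alpha\cdot F(\x)),\qquad
 S^*(\alpha)=S^*(\alpha;B)=\sup_g\frac1{B^n}\Bigl|\sum_{|\x|\leq B}\e(\alpha\cdot F(\x)+g(\x))\Bigr|,
\]
where \(g\) runs over real polynomials of degree less than \(d\). The function \(S^*\) is continuous and \(O(1)\).

\subsection{Differencing and good primes}

For a form \(G\) of degree \(d\) and \(\h=(\h_1,\ldots,\h_{d-1})\), let
\[
 \Gamma^G(\h)=\partial_{\h_1}\cdots\partial_{\h_{d-1}}\nabla G.
\]
This is a vector of \(n\) multilinear forms. If \(G\) is real, put
\[
 \mathcal V_G(H)=\{\h\in\ZZ^{(d-1)n}:|\h|<H,\ \|\Gamma^G(\h)\|<H^{d-1}B^{-d}\}.
\]
We need Birch's form of Weyl's inequality with \(\log H\) in place of \(\log B\). It holds for every \(n\geq1\).

\begin{lemma}\label{lem:weyl}
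Let \(f\) be a real polynomial of degree at most \(d\), whose part of degree \(d\) is \(G\). Let \(\mathcal B\subset[-B,B]^n\) be a box, and let \(1\leq H\leq B\). Then
\[
 \Bigl|\frac1{B^n}\sum_{\x\in\mathcal B\cap\ZZ^n}\e(f(\x))\Bigr|^{2^{d-1}}
 \ll(\log2H)^n\,\frac{\#\mathcal V_G(H)}{H^{(d-1)n}}.
\]
\end{lemma}

\begin{proof}
After \(d-1\) differencing steps, as in \cite[Lemma~2.1]{birch}, the left side is
\[
 \ll B^{-(d-1)n}\sum_{|\h|\leq2B}\prod_{i=1}^n\min\{1,(B\|\Gamma_i^G(\h)\|)^{-1}\}.
\]
The terms with \(\|\Gamma^G(\h)\|>H^n/B\) contribute \(O(H^{-n})\). This is acceptable, since \(\mathcal V_G(H)\) contains \(\gg H^{(d-2)n}\) points with \(\h_1=0\).

For the other terms, cut \(\TT^n\) into half-open cubes of side \(1/\lceil B\rceil\). The number of \(\h\) with \(\Gamma^G(\h)\) in a given cube is \(O(\#\mathcal V_G(B))\). Indeed, we may treat each \(\h_j\) in turn, splitting its range and that of \(\Gamma^G\) into \(O(1)\) pieces and subtracting a fixed solution within each piece. Summing over the relevant cubes gives
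\[
 O\bigl((\log2H)^nB^{-(d-1)n}\#\mathcal V_G(B)\bigr).
\]
Finally, apply Davenport's shrinking lemma \cite[Lemma~2.3]{birch} to each \(\h_j\), as in \cite[Lemma~2.4]{birch}. Its constant depends only on \(n\), and it yields \(\#\mathcal V_G(B)\ll(B/H)^{(d-1)n}\#\mathcal V_G(H)\).
\end{proof}

The definition of \(\sigma(F)\) makes sense over any algebraically closed field. The equations \(\nabla(b\cdot F)=0\) are homogeneous in \(\x\), and \(b\) ranges over a projective space. By semicontinuity of fibre dimension and properness, the condition \(\sigma(F)>\sigma\) is closed over \(\ZZ\). Hence there is a finite set \(\mathcal P\) of integer polynomials, depending only on \(d,n,R,\sigma\), such that in every characteristic
\begin{equation}\label{eq:open}
 \sigma(F)\leq\sigma\quad\Longleftrightarrow\quad P(F)\neq0\text{ for some }P\in\mathcal P.
\end{equation}
For an integral form \(G\), let \(\pi_G(q)\) be the proportion of \(\h\bmod q\) with \(q\mid\Gamma^G(\h)\). It is multiplicative in \(q\).

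\begin{lemma}\label{lem:good}
There is a positive integer \(\Delta\ll A^{O(1)}\) with the following property. Let \(p\nmid\Delta\) be prime, and let \(G=b\cdot F\) with \(b\in\ZZ^R\setminus p\ZZ^R\). Then
\begin{align}
 \#\{|\h|<H:p\mid\Gamma^G(\h)\}&\ll H^{(d-2)n+\sigma},&&\text{for }1\leq H\leq p,\label{eq:good-short}\\
 \pi_G(p^k)&\leq p^{-k(n-\sigma-1)/(d-1)},&&\text{for }k\geq1.\label{eq:good-power}
\end{align}
\end{lemma}

\begin{proof}
Take \(\Delta=C!\,|P(F)|\), where \(P\in\mathcal P\) does not vanish at \(F\) and \(C>d\) is a large integer. Over \(\overline{\mathbb F}_p\), the locus \(\nabla G=0\) then has dimension at most \(\sigma\). We have \(\Gamma^G(\x,\ldots,\x)=(d-1)!\,\nabla G(\x)\), and the diagonal has codimension \((d-2)n\). So the cone \(\Gamma^G=0\) has dimension at most \((d-2)n+\sigma\). It has bounded degree, and the Schwartz--Zippel bound gives \eqref{eq:good-short}. In particular \(\pi_G(p)\leq p^{\sigma+1-n}\) if \(C\) is large.

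Clearly \(\pi_G(p^k)\leq\pi_G(p)\). For \eqref{eq:good-power} it therefore suffices to prove that
\begin{equation}\label{eq:recursion}
 \pi_G(p^k)\leq\pi_G(p)\,\pi_G(p^{k-d+1}),\qquad\text{for }k\geq d.
\end{equation}
Fix a solution \(\uu\) modulo \(p\), and write \(\h=\uu+p\vv\). The proportion of \(\vv\) that give a solution modulo \(p^k\) is the mean of \(\e(\mathbf w\cdot\Gamma^G(\uu+p\vv)/p^k)\) over \(\vv\) and \(\mathbf w\). The phase is affine in \(\vv_1\). The modulus of its mean over \(\vv_1\) equals the mean obtained by deleting all terms that do not involve \(\vv_1\). Deleting these terms thus gives an upper bound for the modulus of the full mean (compare \cite{lovett}). We repeat this for \(\vv_2,\ldots,\vv_{d-1}\) and are left with the phase \(p^{d-1-k}\mathbf w\cdot\Gamma^G(\vv)\). Its mean is \(\pi_G(p^{k-d+1})\), which proves \eqref{eq:recursion}.
\end{proof}

\subsection{The measure of the large values}

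The prime in the next proof is chosen according to the size of the sum, which makes \eqref{eq:good-short} sufficient.

\begin{proposition}\label{prop:large-values}
For \(B\geq1\) and \(0<\lambda\leq1\), we have
\[
 \meas\{\alpha\in\TT^R:S^*(\alpha)\geq\lambda\}\ll B^{-Rd}\lambda^{-\kappa-\eps}(\log2A)^R.
\]
\end{proposition}

\begin{proof}
Call the set \(\mathcal E\), and put \(H=C\lambda^{-(2^d+\eps)/(n-\sigma)}\) with \(C\) large. It is enough to show that
\begin{equation}\label{eq:target}
 \meas\mathcal E\ll(H^dB^{-d}\log2A)^R.
\end{equation}
We may assume that \(H\leq B\). By Chebyshev's estimate there is a prime \(p\nmid\Delta\) with \(H\leq p\ll H+\log2A\). Let \(Q\geq1\) be the largest power of \(p\) with \(Q\leq B^dH^{1-d}\).

Suppose that \(\alpha\) and \(\alpha+b/Q\) both lie in \(\mathcal E\), where \(b\in\ZZ^R\setminus Q\ZZ^R\). Multiply one large sum by the conjugate of the other. For some \(g_1,g_2\) of degree less than \(d\), we get
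\[
 \lambda^2B^{2n}\ll\sum_{|\mathbf z|\leq2B}\Biggl|\sum_{\substack{|\x|\leq B\\|\x+\mathbf z|\leq B}}
 \e\Bigl(\frac{b\cdot F(\x)}Q+\alpha\cdot\bigl(F(\x)-F(\x+\mathbf z)\bigr)+g_1(\x)-g_2(\x+\mathbf z)\Bigr)\Biggr|.
\]
For every \(\mathbf z\), the part of the phase of degree \(d\) in \(\x\) is \(G=b\cdot F/Q\). Since \(H^{d-1}B^{-d}\leq1/Q\), each \(\h\in\mathcal V_G(H)\) satisfies \(Q\mid\Gamma^{b\cdot F}(\h)\). Write \(b=p^jb'\) with \(b'\notin p\ZZ^R\). Then \(p^{j+1}\mid Q\), so \(p\mid\Gamma^{b'\cdot F}(\h)\). Lemma~\ref{lem:weyl} and \eqref{eq:good-short} now give
\[
 \lambda^{2^d}\ll(\log2H)^nH^{\sigma-n}=(\log2H)^nC^{\sigma-n}\lambda^{2^d+\eps},
\]
with a constant independent of \(C\). This is false when \(C\) is large.

The \(Q^R\) translates \(\mathcal E+b/Q\), for \(b\bmod Q\), are therefore disjoint. Thus \(\meas\mathcal E\leq Q^{-R}\), and \eqref{eq:target} follows from \(pQ>B^dH^{1-d}\).
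\end{proof}

Summing over dyadic ranges, we deduce that
\begin{equation}\label{eq:small-values}
 \int_{S^*(\alpha)\leq\lambda}S^*(\alpha)\dint\alpha\ll B^{-Rd}\lambda^{1-\kappa-\eps}(\log2A)^R,
 \qquad\text{for }0<\lambda\leq1.
\end{equation}

\subsection{A saving in the height}

The next two lemmas give a second bound for the same measure. It is poor in \(\lambda\), but it improves as \(A\) grows.

\begin{lemma}\label{lem:inverse}
There is \(C_1=C_1(d,n)\) such that the following holds. Let \(0<\lambda\leq1\) and \(L=(2/\lambda)^{C_1}\). If \(S^*(\alpha)\geq\lambda\), then \(\|q\alpha\cdot F\|\leq LB^{-d}\) for some positive integer \(q\leq L\).
\end{lemma}

\begin{proof}
Put \(G=\alpha\cdot F\) and \(H=C\lambda^{-2^d}\) with \(C\) large. If \(H>B\), we may take \(q=1\). Otherwise, let \(\uu\) be a nonzero element of \(\mathcal U=\{0,\ldots,d\}^n\). The integer points with \(|\x|\leq B\) split into \(O(B^{n-1})\) progressions with difference \(\uu\). On one of them we find a Weyl sum in one variable of size \(\gg\lambda B\), whose coefficient of degree \(d\) is \(G(\uu)\).

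Apply Lemma~\ref{lem:weyl} with \(n=1\). The tuples with \(h_1\cdots h_{d-1}=0\) contribute \(O(H^{-1}\log2H)\) to its right side, which is too little when \(C\) is large. Some other tuple is therefore counted. It gives a positive integer \(q_\uu\leq d!H^{d-1}\) with \(\|q_\uu G(\uu)\|<H^{d-1}B^{-d}\).

By Lagrange interpolation in each variable,
\begin{equation}\label{eq:interpolation}
 (d!)^nG=\sum_{\uu\in\mathcal U}G(\uu)\,P_\uu,
\end{equation}
where the \(P_\uu\in\ZZ[\x]\) depend only on \(d\) and \(n\). We take \(q=(d!)^n\prod_{\uu\neq0}q_\uu\).
\end{proof}

\begin{lemma}\label{lem:torus}
For \(\rho>0\), we have
\[
 \meas\{\alpha\in\TT^R:\|\alpha\cdot F\|\leq\rho\}\ll\rho^R(A^{-1}+\rho).
\]
\end{lemma}

\begin{proof}
We may assume that \(\rho\leq1\). Let \(U\subset\RR^N\) be the span of \(F\), and let \(\Lambda\) be the orthogonal projection of \(\ZZ^N\) to \(U^\perp\). This is a lattice of covolume \(1/A\), generated by vectors of length at most \(1\). Its successive minima therefore satisfy \(\mu_i\leq1\) and \(\prod_i\mu_i\asymp1/A\).

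Since \(F\) is primitive, the map \(\alpha\mapsto\alpha\cdot F\) identifies \(\TT^R\) with \(U/(U\cap\ZZ^N)\), which has volume \(A\). Each point of \(\Lambda\) of length \(O(\rho)\) accounts for a part of this torus of volume \(O(\rho^R)\), and no other point contributes. The measure is thus
\[
 \ll\frac{\rho^R}A\prod_i\Bigl(1+\frac\rho{\mu_i}\Bigr)\ll\rho^R\prod_i(\mu_i+\rho)\ll\rho^R(A^{-1}+\rho).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:integral}
There is \(\delta=\delta(d,n,R)>0\) such that, if \(A\ll B^{O(1)}\), then
\[
 \int_{\TT^R}S^*(\alpha)\dint\alpha\ll B^{-Rd}\min\{A,B\}^{-\delta}.
\]
\end{proposition}

\begin{proof}
Put \(M=\min\{A,B\}\), so that \(\log2A\ll\log2M\). Multiplication by \(q\) preserves measure on \(\TT^R\). Lemmas~\ref{lem:inverse} and~\ref{lem:torus} therefore give
\[
 \meas\{\alpha:S^*(\alpha)\geq\lambda\}\ll L\,(LB^{-d})^R(A^{-1}+LB^{-d})\ll L^{R+2}M^{-1}B^{-Rd}.
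\]
Take \(\lambda=M^{-1/(2C_1(R+2))}\). This set then contributes \(O(M^{-1/2}B^{-Rd})\) to the integral, and \eqref{eq:small-values} handles its complement.
\end{proof}

\subsection{The local factors}

Let \(\Omega\) be the set of triples \((q,a,\gamma)\) with \(q\geq1\), \(a\in(\ZZ/q\ZZ)^R\), \(\gcd(a,q)=1\) and \(\gamma\in\RR^R\). Give it the product \(\mu\) of counting measure and Lebesgue measure. Put
\[
 E_q(a)=q^{-n}\sum_{\x\bmod q}\e(a\cdot F(\x)/q),\qquad
 I(\gamma)=\int_{[-1,1]^n}\e(\gamma\cdot F(\x))\dint\x,
\]
and \(\Phi(q,a,\gamma)=E_q(a)I(\gamma)\). By definition,
\begin{equation}\label{eq:constant}
 \mathfrak S(m)\,\mathfrak J(t)=\int_\Omega\Phi(q,a,\gamma)\,\e(-a\cdot m/q-\gamma\cdot t)\dint\mu.
\end{equation}
Splitting into classes modulo \(q\leq B\) and comparing each sum with an integral, we obtain from \eqref{eq:reduced} that
\begin{equation}\label{eq:approximation}
 B^{-n}S(a/q+\gamma B^{-d})=\Phi(q,a,\gamma)+O\bigl(q(1+A|\gamma|)/B\bigr).
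\end{equation}

\begin{lemma}\label{lem:local}
Let \(s=dR+\kappa/2\) and \(0<\lambda\ll1\). Then
\begin{align}
 \int_{|\Phi|\leq\lambda}|\Phi|\dint\mu&\ll\lambda^{1-\kappa-\eps}(\log2A)^R,\label{eq:local-small}\\
 |\Phi(q,a,\gamma)|&\ll\max\{q,|\gamma|\}^{-1/(2d)},\label{eq:local-decay}\\
 \int_\Omega|\Phi|^s\dint\mu&\ll A^{-1+\eps}.\label{eq:local-moment}
\end{align}
\end{lemma}

\begin{proof}
Fix \(F\), \(\lambda\) and a compact subset of \(\Omega\), and let \(B\to\infty\). On this subset the map \((q,a,\gamma)\mapsto a/q+\gamma B^{-d}\) is eventually injective, and it multiplies measure by \(B^{-Rd}\). By \eqref{eq:approximation}, it eventually sends points with \(|\Phi|\geq2\lambda\) to points with \(S^*\geq\lambda\). Proposition~\ref{prop:large-values} gives \(\mu\{|\Phi|\geq2\lambda\}\ll\lambda^{-\kappa-\eps}(\log2A)^R\), and \eqref{eq:local-small} follows.

Next let \(G=\gamma\cdot F\). By \eqref{eq:interpolation}, some \(\uu\in\mathcal U\) has \(|G(\uu)|\gg|G|\). Van der Corput's lemma on the lines in direction \(\uu\) gives
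\begin{equation}\label{eq:real-decay}
 I(\gamma)\ll(1+|\gamma\cdot F|)^{-1/d}.
\end{equation}
If instead \(G=a\cdot F\) with \(a\notin p\ZZ^R\), then \(G\) is nonzero modulo \(p\), because \(F\) is primitive. By \eqref{eq:interpolation}, some \(\uu\in\mathcal U\) has \(v_p(G(\uu))\leq v_p((d!)^n)\). Hua \cite[Chapter~I]{hua} proved that \(\sum_{t\bmod p^k}\e(f(t)/p^k)\ll_dp^{k-k/d}\) whenever \(f\in\ZZ[t]\) has degree at most \(d\) and is nonconstant modulo \(p\). Apply this to \(G(\x+t\uu)-G(\x)\), after removing a bounded power of \(p\), and average over \(\x\). We find that
\begin{equation}\label{eq:hua}
 E_{p^k}(a)\ll p^{-k/d}.
\end{equation}
The Chinese remainder theorem gives \(E_q(a)\ll q^{-1/(2d)}\). Together with \eqref{eq:real-decay} and \eqref{eq:reduced}, this proves \eqref{eq:local-decay}.

The integral in \eqref{eq:local-moment} equals
\[
 \int_{\RR^R}|I(\gamma)|^s\dint\gamma\;\prod_p\Bigl(1+\sum_{k\geq1}\sum_{\substack{a\bmod p^k\\\gcd(a,p)=1}}|E_{p^k}(a)|^s\Bigr).
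\]
The map \(\gamma\mapsto\gamma\cdot F\) multiplies volume by \(A\), and \(s>dR\). So the first factor is \(O(A^{-1})\) by \eqref{eq:real-decay}. By \eqref{eq:hua}, every Euler factor is \(O(1)\). If \(p\nmid\Delta\), then Weyl differencing and \eqref{eq:good-power} give
\[
 |E_{p^k}(a)|\leq\pi_{a\cdot F}(p^k)^{1/2^{d-1}}\leq p^{-2Rk},
\]
so the Euler factor is \(1+O(p^{-2})\). The product is therefore \(O(\Delta^\eps)\), which proves \eqref{eq:local-moment}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first prove Theorems~\ref{thm:upper} and~\ref{thm:constant}, which together settle the case of large height.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Translation does not change the leading forms, so we take \(\x_0=0\). We may assume that \(B\) is large. Put \(\sigma=\sigma(F)\), and let \(Z\) be the set of zeros to be counted.

Let \(W\) be the space of rational polynomials of degree at most \(d\) that vanish on \(Z\), and let \(V\) be the space of their parts of degree \(d\). The space \(W\) is cut out by linear equations with integer coefficients of size at most \(B^d\). Hence \(V\) has a basis \(G=(G_1,\ldots,G_t)\) of integral forms with coefficients of size \(B^{O(1)}\). The forms \(F_i\) lie in \(V\otimes\CC\). They are linearly independent because \(\sigma<n\), so \(t\geq R\).

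We claim that there is a primitive system \(F'\in V^R\) with
\begin{equation}\label{eq:replacement}
 \sigma(F')\leq\sigma,\qquad\min\{A(F),B\}\leq A(F')\leq B^{O(1)}.
\end{equation}
If \(t=R\), any basis of \(V\cap\ZZ^N\) will do.

Suppose that \(t>R\). Put \(K=\lceil B\rceil^{N+1}\), and consider the systems \(XG\), where \(X\) is one of the \((2K+1)^{Rt}\) integer \(R\times t\) matrices with \(|X|\leq K\). By \eqref{eq:open}, there is \(P\in\mathcal P\) such that \(P(XG)\) is a nonzero polynomial in \(X\). Its degree is bounded. So at least half of the matrices satisfy \(\sigma(XG)\leq\sigma\), and for these \(XG\) spans a space of dimension \(R\).

A rational space of dimension \(R\) and height at most \(B\) has a basis of integral forms of size \(O(B)\). There are therefore \(O(B^{NR})\) such spaces. Each is the span of \(XG\) for at most \((2K+1)^{R^2}\) of our matrices. In total they account for a proportion \(O(B^{NR}K^{-R})=O(B^{-R})\) of the matrices. We can thus choose \(X\) such that \(\sigma(XG)\leq\sigma\) and \(A(XG)>B\). A primitive system with the same span as \(XG\) satisfies \eqref{eq:replacement}.

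Choose \(f'\in W^R\) with leading forms \(F'\). Put \(k(\alpha)=\prod_{i=1}^R\max\{0,1-|\alpha_i|\}\). The Fourier transform of \(k\) is nonnegative and equals \(1\) at the origin, and the integer translates of \(k\) sum to \(1\). Defining \(S^*\) with \(F'\), we obtain
\[
 \#Z\leq\int_{\RR^R}k(\alpha)\sum_{|\x|\leq B}\e(\alpha\cdot f'(\x))\dint\alpha\leq B^n\int_{\TT^R}S^*(\alpha)\dint\alpha.
\]
The theorem follows from Proposition~\ref{prop:integral} and \eqref{eq:replacement}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
By \eqref{eq:local-small} and \eqref{eq:local-moment},
\[
 \int_\Omega|\Phi|\dint\mu\ll A^\eps\bigl(\lambda^{1-\kappa-\eps}+\lambda^{1-s}A^{-1}\bigr).
\]
Take \(\lambda=A^{-1/(s-\kappa)}\). Since \(s-\kappa<dR\), the right side is \(O(A^{-(1-\kappa)/(dR)})\) once \(\eps\) is small. The theorem now follows from \eqref{eq:constant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
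Put \(\theta=1/(2R+5)\) and \(Y=B^\theta\). If \(A>Y^{1/(2R)}\), or if \(B\) is bounded, then Theorems~\ref{thm:upper} and~\ref{thm:constant} show that the count and the main term are both \(O(B^{n-Rd-\delta})\) for some \(\delta>0\). We therefore suppose that \(B\) is large and \(A\leq Y^{1/(2R)}\).

Let \(\Omega(Y)\) be the part of \(\Omega\) on which \(\max\{q,|\gamma|\}\leq Y\). The map \((q,a,\gamma)\mapsto a/q+\gamma B^{-d}\) is injective on \(\Omega(Y)\). Call its image \(\mathfrak M\).

Put \(L=Y^{1/(4R)}\) and \(\lambda=2L^{-1/C_1}\). We show that \(S^*(\alpha)\geq\lambda\) implies \(\alpha\in\mathfrak M\). Lemma~\ref{lem:inverse} gives \(q\leq L\) with \(\|q\alpha\cdot F\|\leq LB^{-d}\). The coefficient matrix of \(F\) has entries \(O(A)\), and it has an \(R\times R\) minor \(D\) with \(1\leq|D|\leq A\). By Cramer's rule, \(\alpha\) lies within \(O(A^{R-1}LB^{-d})\) of a rational vector with denominator \(q|D|\). Since \(q|D|\leq Y^{3/4}\) and \(A^{R-1}L\leq Y^{1/2}\), we have \(\alpha\in\mathfrak M\).

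It follows from \eqref{eq:small-values} that
\[
 \int_{\TT^R\setminus\mathfrak M}|S(\alpha)|\dint\alpha\ll B^{n-Rd+\eps}\lambda^{1-\kappa},
\]
which saves a fixed power of \(B\). On \(\mathfrak M\) we use \eqref{eq:approximation}. As \(\mu(\Omega(Y))\ll Y^{2R+1}\), we get
\[
 B^{Rd-n}\int_{\mathfrak M}S(\alpha)\e(-\alpha\cdot m)\dint\alpha
 =\int_{\Omega(Y)}\Phi\,\e\Bigl(-\frac{a\cdot m}q-\frac{\gamma\cdot m}{B^d}\Bigr)\dint\mu+O\Bigl(\frac{Y^{2R+4}}B\Bigr).
\]
The error term is \(O(B^{-\theta})\). By \eqref{eq:local-decay} and \eqref{eq:local-small}, extending the integral to \(\Omega\) costs \(O(B^\eps Y^{-(1-\kappa)/(2d)})\). Now \eqref{eq:asymptotic} follows from \eqref{eq:constant} and orthogonality. All of the savings depend only on \(d,n,R\), because \(1-\kappa\geq1/n\).
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

In this section \(R=1\). The major arcs will include denominators that may be almost as large as \(B^d\), so \eqref{eq:approximation} is not available. The next lemma takes its place. Write \(c_q(k)=\sum_{r\mid(q,k)}r\,\mu(q/r)\) for the Ramanujan sum, where in this formula \(\mu\) is the M\"obius function.

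\begin{lemma}\label{lem:discrepancy}
Let \(\psi\colon\RR\to\CC\) have supremum and total variation \(O(1)\). For all \(q\geq1\) and \(B\geq1\),
\[
 \sum_{|\x|\leq B}c_q(F(\x))\psi(F(\x))
 =\sum_{\substack{a\bmod q\\(a,q)=1}}E_q(a)\int_{|\vv|\leq B}\psi(F(\vv))\dint\vv+O(q^{1+\eps}B^{n-1}).
\]
\end{lemma}

\begin{proof}
Let \(g\in\ZZ[t]\) have degree at most \(d\). We first note that the solutions of \(r\mid g(t)\) form a disjoint union of \(O(r^\eps)\) residue classes, to moduli dividing \(r\). By the Chinese remainder theorem, it suffices to show that \(d\) classes are enough when \(r=p^k\) and \(g\) is nonconstant. Let \(t_0\) be a solution, and let \(\xi\in\overline{\QQ}_p\) be a root of \(g\) nearest to \(t_0\). If \(|t-\xi|_p\leq|t_0-\xi|_p\), then \(|t-\xi'|_p\leq|t_0-\xi'|_p\) for every root \(\xi'\), and hence \(|g(t)|_p\leq|g(t_0)|_p\). The solutions are thus the integers in at most \(d\) discs, as required.

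The function \(\psi\circ f\) has bounded variation for every real polynomial \(f\) of degree at most \(d\) in one variable. Summing over each residue class in turn, we get
\[
 \sum_{\substack{|t|\leq B\\r\mid g(t)}}\psi(f(t))
 =\frac{\#\{u\bmod r:r\mid g(u)\}}r\int_{-B}^B\psi(f(v))\dint v+O(r^\eps).
\]
Now sum \(\mathbf 1_{r\mid F(\uu)}\psi(F(\vv))\) over \(\uu=\vv=\x\) with \(|\x|\leq B\). Using the last formula on one coordinate at a time, we replace the sum over \(x_i\) by a mean over \(u_i\bmod r\) and an integral over \(v_i\). Each replacement costs \(O(r^\eps B^{n-1})\). The lemma follows on inserting the result into the formula for \(c_q\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Theorem~\ref{thm:constant} we may assume that \(B\) is large. Put
\[
 H=B^{\eta/(2d)},\qquad\rho=H^{d-1}B^{-d},\qquad Q_0=CAH^{d-1},
\]
with \(C\) chosen so that \(|\Gamma^F(\h)|\leq Q_0\) for \(|\h|<H\). Since \(A\leq B^{d-\eta}\), we have \(\rho Q_0<1/4\). Let \(\mathcal Q\) be the set of \(q\leq Q_0\) whose largest divisor coprime to \(\Delta\) is at most \(H^{1/2}\). By Rankin's trick, \(O((\Delta Q_0)^\eps)\) integers up to \(Q_0\) are composed of primes dividing \(\Delta\). Hence
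\begin{equation}\label{eq:few-moduli}
 \#\mathcal Q\ll H^{1/2}B^\eps.
\end{equation}

We claim that, for every \(B'\geq B\),
\begin{equation}\label{eq:claim}
 S^*(\alpha;B')\geq B^{-d-1}\quad\Longrightarrow\quad|q\alpha-a|<H^{d-1}B'^{-d}
\end{equation}
for some \(q\in\mathcal Q\) and some \(a\) coprime to \(q\). Let \(\mathcal V\) be the set \(\mathcal V_{\alpha F}(H)\), defined with \(B'\) in place of \(B\). Lemma~\ref{lem:weyl} gives
\begin{equation}\label{eq:dense}
 H^{-(d-1)n}\#\mathcal V\gg B^{-(d+1)2^{d-1}-\eps}.
\end{equation}
On the other hand, the hypothesis on \(n-\sigma\) implies that
\begin{equation}\label{eq:gap}
 \frac\eta{2d}\cdot\frac{n-\sigma-1}{2(d-1)}>(d+1)2^{d-1}.
\end{equation}
By \eqref{eq:good-short} with any large prime, \(\Gamma^F\) cannot vanish on all of \(\mathcal V\). One of its nonzero values yields a reduced fraction \(a/q\) with \(q\leq Q_0\) and \(|q\alpha-a|<H^{d-1}B'^{-d}\leq\rho\).

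Let \(k=\Gamma_i^F(\h)\) for any \(\h\in\mathcal V\) and any \(i\), and let \(l\) be the integer nearest to \(k\alpha\). Then
\[
 |ka-ql|\leq|k|\,|q\alpha-a|+q\,|k\alpha-l|\leq2\rho Q_0<1,
\]
so \(q\mid k\). Thus \(q\mid\Gamma^F(\h)\) throughout \(\mathcal V\).

Suppose that \(q\notin\mathcal Q\). Then \(q\) has a divisor \(w\) coprime to \(\Delta\) such that either \(w\) is a prime exceeding \(H\), or \(H^{1/2}<w\leq H\). We use \eqref{eq:good-short} in the first case and \eqref{eq:good-power} in the second. In both cases
\[
 H^{-(d-1)n}\#\mathcal V\ll H^{-(n-\sigma-1)/(2(d-1))}.
\]
This contradicts \eqref{eq:dense} and \eqref{eq:gap}, and so \eqref{eq:claim} holds.

Fix an even smooth function \(\chi\colon\RR\to[0,1]\) that is supported in \([-2,2]\) and equals \(1\) on \([-1,1]\). Put
\[
 \phi(\alpha)=\sum_{q\in\mathcal Q}\ \sum_{\substack{a\in\ZZ\\(a,q)=1}}\chi\Bigl(\frac{q\alpha-a}\rho\Bigr).
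\]
The summands have disjoint supports, because \(4\rho Q_0<1\). So \(0\leq\phi\leq1\). By \eqref{eq:claim} with \(B'=B\), we have \(|S(\alpha)|<B^{n-d-1}\) wherever \(\phi(\alpha)\neq1\). Therefore
\begin{align*}
 N_F(B;0)&=\int_\TT\phi(\alpha)S(\alpha)\dint\alpha+O(B^{n-d-1})\\
 &=\sum_{q\in\mathcal Q}\frac\rho q\sum_{|\x|\leq B}c_q(F(\x))\,\widehat\chi\Bigl(\frac{\rho F(\x)}q\Bigr)+O(B^{n-d-1}).
\end{align*}
Apply Lemma~\ref{lem:discrepancy} to each inner sum. By \eqref{eq:few-moduli}, the total error is \(O(H^{1/2}\rho B^{n-1+\eps})=O(B^{n-d-1+\eta})\). After rescaling the integral, the main term is
\[
 B^{n-d}\int_\Omega\mathbf 1_{q\in\mathcal Q}\,\chi(q\gamma H^{1-d})\,\Phi(q,a,\gamma)\dint\mu.
\]

It remains to remove the weight from this integral. Suppose that \(|\Phi(q,a,\gamma)|>B^{-d-1}\). Keeping \(B\) and \(H\) fixed, let \(B'\to\infty\). By \eqref{eq:approximation}, the point \(\alpha=a/q+\gamma B'^{-d}\) eventually satisfies the hypothesis of \eqref{eq:claim}. The fraction supplied by \eqref{eq:claim} has denominator at most \(Q_0\), so it eventually equals \(a/q\). Hence \(q\in\mathcal Q\) and \(q|\gamma|<H^{d-1}\), and the weight is \(1\) at \((q,a,\gamma)\). By \eqref{eq:local-small}, the integral differs from \(c_F\) by \(O(B^{-(d+1)(1-\kappa)+\eps})\). Since \(\kappa\leq\eta/(2d^2)\), this is \(O(B^{-1})\).
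\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:least}]
Take \(B=Cc_F^{-1/(1-\eta)}\) with \(C\) large. Theorem~\ref{thm:constant} gives \(c_F\ll1\) and \(A\ll c_F^{-d/(1-\kappa)}\). Since \(\kappa\leq\eta/(2d^2)\), we have \((d-\eta)/(1-\eta)\geq d/(1-\kappa)\). Hence \(B\) is large and \(B^{d-\eta}\geq A\). As \(c_FB^{1-\eta}=C^{1-\eta}\), Theorem~\ref{thm:sharp} gives \(N_F(B;0)\geq B^{n-d-1+\eta}\). By the Schwartz--Zippel bound, only \(O(B^\sigma)\) of these zeros are singular, and \(\sigma<n-d-1\).
\end{proof}

\begin{remark}\label{rem:sharp}
The exponent \(n-d-1\) is the limit in Theorem~\ref{thm:sharp} when \(c_F>0\), since \(N_F(B;0)\) is constant between consecutive integers \(B\).

For the other two exponents, let \(p\) be a large prime and consider
\[
 F^{(p)}=x_1^d+\cdots+x_{n-1}^d-p^dx_n^d,
\]
which has height \(\asymp p^d\). Let \(F^{(1)}\) be the same form with \(p\) replaced by \(1\). It has a nonsingular rational zero, so \(c_{F^{(1)}}>0\). The two forms have the same \(\ell\)-adic density for every prime \(\ell\neq p\). The \(p\)-adic density of \(F^{(p)}\) is at least \(1/2\), by Weil's bound and Hensel's lemma. Its singular integral is at least \(1/p\) times that of \(F^{(1)}\). Thus
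\[
 c_{F^{(p)}}\gg p^{-1}\gg A(F^{(p)})^{-1/d}.
\]
For \(R=1\), the exponent in Theorem~\ref{thm:constant} therefore cannot be taken below \(-1/d\). If \(d\) is even, every nonzero integer zero of \(F^{(p)}\) has \(|\x|\gg p\gg c_{F^{(p)}}^{-1}\). So the exponent \(1/(1-\eta)\) in Corollary~\ref{cor:least} cannot be replaced by any number less than \(1\).
\end{remark}

\end{document}
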